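\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}

\title{A lower bound of $(\log N)^{2-o(1)}$ for Littlewood's problem on the zeros of cosine polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Littlewood asked how few zeros in a period a sum of $N$ cosines with distinct non-negative integer frequencies can have. We prove that every such sum changes sign at least $(\log N)^{2-o(1)}$ times. The previous lower bound, due to Bedert, was $(\log\log N)^{1-o(1)}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

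For a finite set $A$ of non-negative integers, put $f_A(t)=\sum_{n\in A}\cos nt$. Problem 22 in Littlewood's collection \cite{Li} can be phrased as follows.

\begin{prob}\label{prob}
Determine the least number $Z(N)$ of zeros in $[0,2\pi]$ that $f_A$ can have when $|A|=N$.
\end{prob}

Littlewood suggested that $Z(N)$ might be close to $N$. Borwein, Erd\'elyi, Ferguson and Lockhart \cite{BEFL} refuted this by showing that $Z(N)\ll N^{5/6}\log N$. Konyagin \cite{Ko2} and Ju\v skevi\v cius and Sahasrabudhe \cite{JS} lowered the bound to $O((N\log N)^{2/3})$.

In the other direction, Erd\'elyi \cite{Er1} and Sahasrabudhe \cite{Sa} proved independently that $Z(N)\to\infty$. Sahasrabudhe's argument gives $Z(N)\geqslant(\log\log\log N)^{1/2-o(1)}$, and Erd\'elyi \cite{Er2} raised the exponent to $1-o(1)$. The strongest lower bound in the literature that we know of is Bedert's.

\begin{theorem}[\cite{Be}, Theorem 1.3]\label{thm:bedert}
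If $g(t)=\sum_n a_n\cos nt$ has integer coefficients with $|a_n|\leqslant M$, then the number of its zeros in $[0,2\pi]$ is at least
\[
\frac{c}{1+\log M}\cdot\frac{\log\log|g(0)|}{\log\log\log|g(0)|},
\]
where $c>0$ is absolute.
\end{theorem}

For non-negative coefficients we replace the double logarithm by almost the square of a single logarithm.

\begin{theorem}\label{thm:main}
For every $M\geqslant1$ there is $c(M)>0$ with the following property. If $g(t)=\sum_n a_n\cos nt$ has coefficients in $\{0,1,\dots,M\}$ and $N=g(0)$ is sufficiently large in terms of $M$, then $g$ changes sign at least
\[
c(M)\,\frac{(\log N)^2}{(\log\log N)^6(\log\log\log N)^2}
\]
times in a period.
\end{theorem}

The case $M=1$ is our contribution to Problem \ref{prob}.

\begin{theorem}
$Z(N)\geqslant(\log N)^{2-o(1)}$.
\end{theorem}

This does not determine $Z(N)$, and we do not claim that the exponent $2$ is best possible. Non-negativity of the coefficients is used only in the last section. The structural results leading up to it hold for all bounded integer coefficients.

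\section{Notation, prerequisites and organisation of the paper}

Let $\mathbf T=\mathbf R/\mathbf Z$ and $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to $0$ in $\mathbf T$. Integrals are over $\mathbf T$. For a finitely supported sequence $F$ we write $\hat F(t)=\sum_kF(k)e(kt)$. For a function $\psi$ on $\mathbf T$ we write $\hat\psi(k)=\int\psi(t)e(-kt)\,dt$, and call the support of $\hat\psi$ its spectrum. A polynomial $P(z)$ is viewed as a function on $\mathbf T$ through $z=e(t)$, and $P*F$ is the convolution of its coefficients with $F$. The Fej\'er kernel $\mathcal K_n$ has coefficients $(1-|k|/n)_+$. For a finite interval of integers $I$, define
\[
\|F\|_I=\max\Big\{\Big|\int\hat F\,\overline\psi\Big|:\ \|\psi\|_\infty\leqslant1,\ \psi\text{ has spectrum in }I\Big\}.
\]
This quantity increases with $I$ and is at most $\|\hat F\|_1$.

Throughout, $a$ is a non-zero, even, finitely supported integer sequence with $|a(k)|\leqslant M$, and $f=\hat a$. The integer $d$ exceeds the number of sign changes of $f$ and is sufficiently large in terms of $M$. Let $\Sigma\subset\mathbf T$ consist of the sign changes and the point $0$, so that $|\Sigma|\leqslant d$. Let $s$ be the function with values $\pm1$, constant on each arc of $\mathbf T\setminus\Sigma$, for which $sf=|f|$.

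Implied constants may depend on $M$. Scales are measured in powers of
\[
X=d^C,
\]
where $C=C(M)$ is a large integer. Exponents in expressions $d^{O(1)}$ never depend on $C$, so every such expression is smaller than $X^{1/10}$.

We use two classical facts about Euler's function $\varphi$ and the cyclotomic polynomials $\Phi_m$. First, $\varphi(m)\geqslant\sqrt{m/2}$, and $\varphi(m)\gg m/\log\log m$ for $m\geqslant3$. Second, if $m'<m$ and $m'\nmid m$, then the resultant of $\Phi_{m'}$ and $\Phi_m$ is $\pm1$; see \cite{Ap}.

\bigskip

As in \cite{Er1,Sa,Er2,Be}, we pass from few zeros to an $L^1$ bound, and from there to periodicity of the coefficients. Section \ref{sec:3} shows that $f$ has $L^1$ norm at most about $\sqrt d$ away from $\Sigma$, and defines the \emph{defects}, the places where $a$ breaks a fixed cyclotomic recurrence. We then show that each of the following uses up roughly one unit of this norm:
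\begin{itemize}
\item a factor $X$ in the number of defects (Section \ref{sec:4});
\item a scale at which the defects are dense in some interval (Section \ref{sec:5});
\item any other scale $X^j$ for which some defect has size about $X^j$ (Section \ref{sec:6}).
\end{itemize}
Hence one of the first $d^{1/2+o(1)}$ scales is free of defects. In Section \ref{sec:7} we deduce that, if $a\geqslant0$, then $a$ has no long non-zero periodic stretch. This bounds $f(0)$.

Several tools are borrowed. The exponential weights of Section \ref{sec:4} are those of McGehee, Pigno and Smith \cite{MPS}, from their proof of Littlewood's $L^1$ conjecture (also proved by Konyagin \cite{Ko1}). Bloom and Green \cite{BG} used these weights to extract structure. The Hankel determinant argument goes back to Kronecker, and its use for integer sequences is in the spirit of Cantor \cite{Ca}. Lemma \ref{lem:three} is a variant of a device of Cohen \cite{Co}, and Lemma \ref{lem:notch} is of a kind introduced by Hal\'asz. Alsalem \cite{Al} recently described the $N$-element sets whose exponential sum has $L^1$ norm $O(\log N)$. We do not use that theorem; here all structural parameters have to be polynomial in $d$.

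\section{$L^1$ bounds away from the sign changes}\label{sec:3}

Let $\cU\subset\mathbf T$ be the set of fractions with denominator at most $d^2$, and put $T=\prod_{m\leqslant d^2}\Phi_m$. Then $\deg T=|\cU|\leqslant d^4$. We call $k$ a \emph{defect} if $(T*a)(k)\neq0$, and write $\Lambda$ for the finite set of defects. For $0<\delta<1$ let
\[
\omega_\delta(t)=\min\big(1,\dist(t,\Sigma)/\delta\big).
\]
The aim of this section is to replace $a$ by a sequence that lives near $\Lambda$ and whose transform has small $L^1$ norm. Put $h=2d^{25}$.

\begin{proposition}\label{prop:filter}
There are a number $K\asymp\sqrt d\log d$ and a polynomial $W$ of degree at most $h$ such that, with $F=W*a$, the following hold.
\begin{enumerate}[(i)]
\item $|W|\leqslant1$, $\hat W(0)\geqslant\frac12$ and $|W(t)|\ll d^{20}\dist(t,\Sigma)$. Moreover $|W(t)|\geqslant\frac12$ whenever $\dist(t,\Sigma\cup\cU)\geqslant d^{-14}$.
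\item $\int|f|\,\omega_{1/X}\leqslant K$ and $\|\hat F\|_1\leqslant K$. In particular $|F(k)|\leqslant K$ for all $k$.
\item $F$ vanishes outside $\Lambda+[0,h]$. If $k\in\Lambda$ and $[k-h,k)$ contains no defect, then $|F(k)|\geqslant\frac12$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:budget}
$\int|f|\,\omega_\delta\ll\sqrt d\log(2/\delta)$.
\end{lemma}

\begin{proof}
Put $\Omega=s\omega_\delta$. Then $\int|f|\omega_\delta=\int f\Omega\leqslant M\sum_k|\hat\Omega(k)|$. The function $\Omega$ is bounded by $1$, has total variation at most $2d$ and has Lipschitz constant $1/\delta$. Therefore
\[
\|\Omega(\cdot+u)-\Omega\|_2^2\ll du\min(1,u/\delta)\qquad(u>0).
\]
Taking $u=1/(4n)$ and using Parseval and Cauchy--Schwarz, we get
\[
\sum_{n\leqslant|k|<2n}|\hat\Omega(k)|\ll\sqrt d\,\min\big(1,(n\delta)^{-1/2}\big).
\]
Now sum over $n=1,2,4,\dots$.
\end{proof}

\begin{lemma}\label{lem:notch}
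Let $Y\subset\mathbf T$ be finite and let $y$ be an integer with $2\leqslant y\leqslant e^d$. There is a polynomial $P$ of degree at most $dy|Y|$ such that $|P|\leqslant1$, $\hat P(0)\geqslant1-2|Y|/y$, and
\[
|P(t)|\ll y\dist(t,Y),\qquad |P(t)-1|\ll\frac{|Y|}{y\dist(t,Y)}.
\]
\end{lemma}

\begin{proof}
By taking a product of translates, we may assume $Y=\{0\}$. Let $\rho=1-1/y$ and $n=dy$, so that $\rho^n\leqslant1/y$. Put
\[
H(z)=\frac{(1+\rho)(1-z)}{2(1-\rho z)}=\frac12\Big(1+\frac{\rho-z}{1-\rho z}\Big),\qquad P(z)=H(z)\,\frac{1-\rho^nz^n}{1+\rho^n}.
\]
Then $P$ is a polynomial of degree $n$, and $|P|\leqslant|H|\leqslant1$ on the circle. The other assertions follow from $|1-\rho z|\gg\max(1/y,\|t\|)$ and the identity $1-H=\frac{(1-\rho)(1+z)}{2(1-\rho z)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:filter}]
Let $W$ be given by Lemma \ref{lem:notch} with $Y=\Sigma\cup\cU$ and $y=d^{20}$. Since $|Y|\leqslant2d^4$, (i) holds. We have $|W|\ll\omega_{1/y}$, so (ii) follows from Lemma \ref{lem:budget}. Finally, $W$ vanishes at every root of $T$, so $W=TW'$ for a polynomial $W'$ whose constant coefficient has modulus at least $\frac12$. As $F=W'*(T*a)$ and $T*a$ is integer-valued, (iii) follows.
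\end{proof}

\section{Structural results for the set of defects}\label{sec:4}

We show that every defect is visible in $F$, and deduce that there are few defects.

\begin{proposition}\label{prop:defects}
There are $h_0=d^{O(1)}$ and $\kappa\asymp1/\log\log d$ such that
\begin{enumerate}[(i)]
\item $\|F\|_{[k-h_0,k+h_0]}\geqslant\kappa$ for every $k\in\Lambda$;
\item $|\Lambda|<X^{m_*}$, where $m_*=\lceil7K/\kappa\rceil$.
\end{enumerate}
\end{proposition}

Part (i) needs two lemmas on recurrent sequences.

\begin{lemma}\label{lem:periodic}
Let $(b(k))_{k\geqslant x}$ satisfy a linear recurrence of order less than $m$, and suppose that its first $m^{2M+1}$ terms are integers in $[-M,M]$. Then all its terms are such integers. Moreover, for $k\geqslant x+m$ we have $b(k)=\sum_\xi\beta_\xi\xi^k$, where $0<|\beta_\xi|\leqslant M$ and $\xi$ runs over a Galois-invariant set of fewer than $m$ roots of unity.
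\end{lemma}

\begin{proof}
Each sequence $b-c$ is recurrent of order at most $m$. So $\prod_{c=-M}^M(b-c)$ is recurrent of order at most $m^{2M+1}$, and therefore vanishes identically. A recurrent sequence with finitely many values is eventually equal to a periodic sequence $B$. Both $B$ and $b-B$ satisfy the recurrence, and $b-B$, being eventually zero, vanishes from $x+m$ on. The stated formula is the Fourier expansion of the integer sequence $B$.
\end{proof}

\begin{lemma}\label{lem:norm}
Let $B(k)=\sum_\xi\beta_\xi\xi^k$ be a periodic integer sequence, where all $\beta_\xi\ne0$, and let $m$ be the largest order of a root $\xi$ that occurs. Then the product of $|\beta_\xi|$ over the primitive $m$-th roots of unity is at least $m^{-\varphi(m)}$.
\end{lemma}

\begin{proof}
Write $\sum_{k\geqslant0}B(k)z^k=U(z)/P(z)$, where $P$ is the product of the $\Phi_{m'}$ over the orders $m'$ that occur, and $U\in\mathbf Z[z]$. Then $|\beta_\xi|=|U(\bar\xi)/P'(\bar\xi)|$. With products taken over the primitive $m$-th roots, $\prod|U(\xi)|$ is a positive integer, and
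\[
\prod|P'(\xi)|=\prod|\Phi_m'(\xi)|\cdot\prod_{m'\neq m}|\operatorname{Res}(\Phi_{m'},\Phi_m)|.
\]
The resultants are non-zero integers, and those with $m'\nmid m$ equal $\pm1$. So the right side is at most the same expression for $P=z^m-1$, which is $m^{\varphi(m)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:defects}(i)]
Let $m_0=h^2$, $m_1=4m_0^{2M+10}$, $h_0=2m_1$ and $\kappa=c/\log\log d$, where $c>0$ is small. Suppose that $k\in\Lambda$ and $\|F\|_I<\kappa$, where $I=[k-h_0,k+h_0]$. By the Hahn--Banach theorem, there is a measure $\mu$ of norm less than $\kappa$ with $F(l)=\int e(-lt)\,d\mu(t)$ for all $l\in I$.

\emph{Step 1: $a$ is periodic near $k$.} Let $x=k-m_1/2$ and $\mathcal H_m=(a(x+i+j))_{0\leqslant i,j<m}$. Fix $m\in[m_0,m_1]$. Replace the $j$-th column by the sum, over $0\leqslant l\leqslant j$, of $\hat W(l)$ times the $(j-l)$-th column. This multiplies the determinant by $\hat W(0)^m$.

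The first $h$ new columns have Euclidean norm at most $m^2$. The other $m-h$ are columns of the matrix $(F(x+i+j))$, which has trace norm at most $\kappa m$ by the formula for $F$. So the product of the singular values of this block of $m-h$ columns is at most $(2\kappa)^{m-h}$. Hence
\[
|\det\mathcal H_m|\leqslant2^mm^{2h}(2\kappa)^{m-h}<1.
\]
As the determinant is an integer, it vanishes.

Let $p<m_0$ be maximal with $\det\mathcal H_p\neq0$, where $\det\mathcal H_0=1$. Choose numbers $c_j$ so that
\[
\varepsilon(i)=a(x+i+p)-\sum_{j<p}c_j\,a(x+i+j)
\]
vanishes for $0\leqslant i<p$. If $i\geqslant p$ is the first index with $\varepsilon(i)\ne0$, then column operations give $\det\mathcal H_{i+1}=\pm\varepsilon(i)^{i+1-p}\det\mathcal H_p\neq0$. So $\varepsilon(i)=0$ for all $i<m_1$.

By Lemma \ref{lem:periodic}, $a$ agrees on $[x+m_0,x+m_1)$ with a periodic integer sequence $\sum\beta_\xi\xi^l$ involving fewer than $m_0$ roots of unity, where $|\beta_\xi|\leqslant M$. Their orders are at most $2m_0^2$, so their arguments are $(4m_0^4)^{-1}$-separated in $\mathbf T$. Since $k$ is a defect, the largest order $m$ exceeds $d^2$.

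\emph{Step 2: an upper bound.} Put $n=m_1/4$ and $\gamma_\xi=\beta_\xi W(\bar\xi)$. Then $F(l)=\sum\gamma_\xi\xi^l$ for $|l-k|\leqslant n$. For $\xi=e(\theta)$, average $F(k+l)\xi^{-k-l}$ over $l$ with the weights $\hat{\mathcal K}_n(l)/n$. As $\mathcal K_n(t)/n\leqslant\min(1,(2n\|t\|)^{-2})$, this gives
\[
|\gamma_\xi|\leqslant\frac1n\int\mathcal K_n(t+\theta)\,d|\mu|(t)+O(m_0^9/n^2).
\]
By separation, the functions $\mathcal K_n(t+\theta)/n$ sum to at most $2$. Thus $\sum_\xi|\gamma_\xi|\leqslant3\kappa$.

\emph{Step 3: a lower bound.} We count the reduced fractions with denominator $m$ that lie within $\varrho=d^{-14}$ of $\Sigma\cup\cU$. Each point of $\Sigma$ accounts for at most $2\varrho m+1$ of them. A point of $\cU$ is at distance at least $1/(md^2)$ from all of them, so it accounts for none unless $\varrho md^2\geqslant1$, and in any case for at most $3\varrho md^2$. The total is $O(m/d)$, which is at most $d^{-1/2}\varphi(m)$.

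At the remaining primitive $m$-th roots we have $|W|\geqslant\frac12$. By Lemma \ref{lem:norm}, the bound $|\beta_\xi|\leqslant M$ and $m\leqslant d^{O(1)}$, the geometric mean of the corresponding $|\beta_\xi|$ is $\gg1/m$. Therefore
\[
\sum_\xi|\gamma_\xi|\gg\varphi(m)/m\gg1/\log\log d,
\]
which contradicts Step 2 if $c$ is small.
\end{proof}

For a non-negative trigonometric polynomial $u$, define
\[
u^+=\hat u(0)+2\sum_{l>0}\hat u(l)e(lt),\qquad E(u)=\exp(-u^+).
\]
Since $\re u^+=u$, we have $|E(u)|=e^{-u}$ and $|E(u)-1|\leqslant|u^+|$. The spectrum of $E(u)$ lies in $[0,\infty)$, and its constant coefficient is $e^{-\hat u(0)}$. Put $\ell=11d^3$. Expanding the exponential shows that
\begin{equation}\label{eq:tail}
\sum_{l>\ell n}|\widehat{E(u)}(l)|\leqslant2^{-\ell}\qquad\text{if }\deg u\leqslant n\text{ and }\sum_l|\hat u(l)|\leqslant d^3.
\end{equation}

\begin{lemma}\label{lem:sum}
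Let $\psi_1,\dots,\psi_m$ be bounded by $1$, and let $u_1,\dots,u_m$ be trigonometric polynomials with $u_j\geqslant m^2\sum_{i<j}|\psi_i|^2$. Then
\[
\sum_{j=1}^m\Big|\int\hat F\,E(u_j)\,\overline{\psi_j}\Big|\leqslant3K.
\]
\end{lemma}

\begin{proof}
It suffices to show that $\sum_je^{-u_j(t)}|\psi_j(t)|\leqslant3$ for each $t$. The indices with $|\psi_j(t)|\leqslant1/m$ contribute at most $1$. The $n$-th of the other indices contributes at most $e^{1-n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:defects}(ii)]
Write $m=m_*$ and suppose that $|\Lambda|\geqslant X^m$. By (i), for each $k\in\Lambda$ there is a function bounded by $1$, with spectrum in $[k-h_0,k+h_0]$, whose inner product with $\hat F$ is real and at least $\kappa$. For $1\leqslant j\leqslant m$, let $\psi_j$ be the average of these functions over the $\lambda_j=X^{m+1-j}$ smallest defects. Then
\[
\int\hat F\,\overline{\psi_j}\geqslant\kappa,\qquad\|\psi_j\|_2^2\leqslant(2h_0+1)/\lambda_j.
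\]
With $u_j=m^2\sum_{i<j}|\psi_i|^2$ we obtain $\|E(u_j)-1\|_2\leqslant2\|u_j\|_2\leqslant d^{O(1)}(X\lambda_j)^{-1/2}$.

The function $E(u_j)-1$ has spectrum in $[0,\infty)$. So in $\int\hat F(E(u_j)-1)\overline{\psi_j}$ we may discard the values of $F$ to the right of the spectrum of $\psi_j$. What remains of $F$ has at most $(\lambda_j+h_0)(h+1)$ non-zero values, each of modulus at most $K$. By Cauchy--Schwarz, the integral has modulus at most $d^{O(1)}X^{-1/2}\leqslant\kappa/2$. Lemma \ref{lem:sum} now gives $m\kappa/2\leqslant3K$, which is false.
\end{proof}

\section{The defects are sparse at most scales}\label{sec:5}

A \emph{cell of level $i$} is an interval $[lX^i,(l+1)X^i)$ with $l\in\mathbf Z$. Let $\cN_i(I)$ be the number of such cells that meet $\Lambda\cap I$. We call an integer $j\geqslant4$ \emph{sparse} if $\cN_{j-4}(I)<X^2$ for every interval $I$ of length $X^j$.

\begin{proposition}\label{prop:sparse}
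All but $O(K/\kappa)$ integers $j\geqslant4$ are sparse.
\end{proposition}

The idea is to apply Lemma \ref{lem:sum} at the left end of each dense run of defects. That end may be hidden among other runs, which may be dense at different resolutions. We therefore choose the position and the resolution together.

A \emph{test} with top $j$, base $i<j$ and size $\lambda$ is a set $S$ of $\lambda$ defects, lying in an interval $I$ of length $X^j$, such that:
\begin{enumerate}[(a)]
\item the points of $S$ are $X^i$-separated, and $[k-X^{i-1},k)$ contains no defect for any $k\in S$;
\item $S$ meets at most $4X^{-1/4}\lambda$ cells of level $i+1$;
\item $\cN_i(I')\leqslant4\lambda$ whenever $I'$ is $I$ or a translate of $I$ to the left.
\end{enumerate}

\begin{lemma}\label{lem:tests}
Suppose that $j\geqslant4m_*+3$ is not sparse. Then, for some integer $D\geqslant4$, there are $\lfloor D/4\rfloor$ tests with top $j$ whose bases are at least $3$ and lie in $(j-2D,j)$. Any two of them with the same base have sizes differing by a factor of at least $X/8$.
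\end{lemma}

\begin{proof}
Let $D\in[4,j]$ be maximal such that $\cN_{j-D}(I)\geqslant X^{D/2}$ for some interval $I$ of length $X^j$. By Proposition \ref{prop:defects}(ii), $D\leqslant2m_*$. For intervals $I$ of length $X^j$ define
\[
\beta(I)=\max_{0\leqslant x\leqslant j}\big(\log_X\cN_{j-x}(I)-\Gamma(x)\big),\qquad\Gamma(x)=\frac x4+\frac{(x-D)_+}2,
\]
with $x$ an integer. Some $I$ has $\beta(I)\geqslant D/4$. By the maximality of $D$, the terms with $x\geqslant2D$ are negative.

For each integer $y\in[1,D/4]$, let $I$ be the leftmost interval with $\beta(I)\geqslant y$, and let $x$ attain the maximum for it. Put $i=j-x$ and $\cN=\cN_i(I)$. Since $\cN_j(I)\leqslant2$, we have $1\leqslant x<2D$, and so $i\geqslant3$. Every translate $I'$ of $I$ to the left has $\cN_i(I')<X^{y+\Gamma(x)}$. Applying this to $I'=I-1$ gives
\begin{equation}\label{eq:size}
X^{y+\Gamma(x)}\leqslant\cN\leqslant X^{y+\Gamma(x)}+1.
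\end{equation}
The increments of $\Gamma$ lie in $[\frac14,\frac34]$, so the choice of $x$ also gives
\begin{equation}\label{eq:slopes}
\cN_{i+1}(I)\leqslant X^{-1/4}\cN,\qquad\cN_{i-1}(I)\leqslant X^{3/4}\cN.
\end{equation}

List the cells of level $i$ that meet $\Lambda\cap I$, and choose a point $p\in\Lambda\cap I$ from the third, sixth, ninth and so on. The intervals $[p-X^i,p]$ lie in $I$ and are $X^i$-separated. Say that a defect $k$ is \emph{exposed} if $[k-X^{i-1},k)$ contains no defect. If $[p-X^i,p]$ contains no exposed defect, then every cell of level $i-1$ inside it contains a defect, and there are at least $X-1$ such cells. By \eqref{eq:slopes}, this happens for at most $2X^{-1/4}\cN$ of the points $p$.

Form $S$ by taking one exposed defect from each of the other intervals. Then $\cN/4\leqslant|S|\leqslant\cN$, and (a), (b) and (c) follow. Two values of $y$ that give the same base give the same $x$, so the assertion about sizes follows from \eqref{eq:size}.
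\end{proof}

\begin{lemma}\label{lem:few}
Consider a family of tests with bases at least $3$. Suppose that any two tests with the same base have the same top, and have sizes differing by a factor of at least $X/8$. Then the family has $O(K)$ members.
\end{lemma}

\begin{proof}
Otherwise we can select $m=\lceil13K\rceil\leqslant d$ tests whose bases are congruent modulo $3$. Order them by increasing base, and by decreasing size when the bases are equal. To a test $S$ of base $i$ and size $\lambda$ attach
\[
\psi_S(t)=\frac1\lambda\sum_{k\in S}\frac{F(k)}{|F(k)|}e(kt).
\]
Here $|F(k)|\geqslant\frac12$, by (a) and Proposition \ref{prop:filter}(iii). Split $S$ into its non-empty intersections $S_1,S_2,\dots$ with the cells of level $i+1$, define $\psi_{S_n}$ in the same way, and put
\[
v_S=\sum_n\frac{|S_n|}{\lambda}|\psi_{S_n}|^2.
\]
By convexity, $v_S\geqslant|\psi_S|^2$. Moreover $\deg v_S\leqslant X^{i+1}$ and $\sum_l|\hat v_S(l)|\leqslant1$, and (b) gives $\hat v_S(0)\leqslant4X^{-1/4}$.

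Fix a selected test $S$, with top $j$, base $i$, size $\lambda$ and interval $I$. Let
\[
v=m^2\sum_{S'}v_{S'},\qquad u=m^2\sum_{S''}|\psi_{S''}|^2,
\]
where $S'$ runs over the selected tests with smaller base, and $S''$ over those with base $i$ and larger size. We claim that
\begin{equation}\label{eq:claim}
\Big|\int\hat F\,E(v+u)\,\overline{\psi_S}\Big|\geqslant\frac14.
\end{equation}
By Lemma \ref{lem:sum} this implies $m/4\leqslant3K$, a contradiction.

\emph{The main term.} We have $\deg v\leqslant X^{i-2}$ and $\hat v(0)\leqslant4m^3X^{-1/4}$. For $k\in S$, the sequence $F$ vanishes on $[k-\ell X^{i-2},k)$, by (a). So \eqref{eq:tail} gives
\[
\Big|\int\hat F\,E(v)\,\overline{\psi_S}\Big|\geqslant\tfrac12e^{-\hat v(0)}-K2^{-\ell}\geqslant\tfrac13.
\]

\emph{The error term.} It remains to bound
\[
\mathcal E=\int\hat F\,\big(E(v+u)-E(v)\big)\overline{\psi_S}.
\]
Let $J=[\min I-\ell X^j,\max I]$. The functions $\chi_l(k)=(1-|k/X^i-l|)_+$ form a partition of unity. Let $\chi$ be the sum of those that do not vanish identically on $J$. The function $E(v+u)-E(v)$ has spectrum in $[0,\infty)$, and $\deg(v+u)\leqslant X^j$. By \eqref{eq:tail}, replacing $F$ by $F\chi$ changes $\mathcal E$ by at most $2K2^{-\ell}$.

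By (c), only $O(\ell\lambda)$ of the sequences $F\chi_l$ that make up $F\chi$ are non-zero. Each of them satisfies $|\widehat{F\chi_l}|\leqslant G$, where $G=|\hat F|*\mathcal K_{X^i}$. Since $|E(v+u)-E(v)|\leqslant|u^+|$, we obtain
\[
|\mathcal E|\ll K2^{-\ell}+\ell\lambda\Big(\int G|u^+|^2\Big)^{1/2}\Big(\int G|\psi_S|^2\Big)^{1/2}.
\]
The polynomial $G$ has degree less than $X^i$, and its coefficients are bounded by $K$. Hence, for any trigonometric polynomial $p$,
\[
\int G|p|^2\leqslant K\Big(\sum_l|\hat p(l)|\Big)\max_n\sum_{|l-n|<X^i}|\hat p(l)|.
\]
The sets $S$ and $S''$ are $X^i$-separated. So this bound is $O(K/\lambda)$ for $p=\psi_S$, and $O(K/|S''|)$ for $p=(|\psi_{S''}|^2)^+$. As $|S''|\geqslant X\lambda/8$, we conclude that
\[
|\mathcal E|\ll K2^{-\ell}+\ell m^3KX^{-1/2}.
\]
This is less than $\frac1{12}$, which proves \eqref{eq:claim}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
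Since $\Lambda$ is finite, all sufficiently large $j$ are sparse. Take the largest non-sparse $j\geqslant4m_*+3$ and apply Lemma \ref{lem:tests}. Discard the integers in $(j-2D,j]$ and repeat with those that remain. The discarded intervals are disjoint, so the tests produced satisfy the hypothesis of Lemma \ref{lem:few}. Hence $\sum2D\leqslant16\sum\lfloor D/4\rfloor\ll K$, and the number of non-sparse integers is $O(K+m_*)$.
\end{proof}

\section{A range of frequencies without defects}\label{sec:6}

So far the sign of $f$ has been used only to bound $\|\hat F\|_1$. We now use it again, through a Riesz product.

\begin{proposition}\label{prop:gap}
There is a sparse integer $j$ with $100\leqslant j\ll K\kappa^{-1}\log d$ such that $[X^{j-20},X^{j+20}]$ contains no defect.
\end{proposition}

The Riesz product must be built from defects that do not interact with one another. The following inequality will supply them.

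\begin{lemma}\label{lem:three}
Let $I_1$, $I_2$ and $I_1+I_1-I_2$ be contained in an interval $J$, and suppose that $F$ vanishes on $I_1+I_1-I_2$. Then
\[
\|F\|_J\geqslant\frac{\sqrt5}2\min\big(\|F\|_{I_1},\|F\|_{I_2}\big).
\]
\end{lemma}

\begin{proof}
Choose $\psi_n$ bounded by $1$, with spectrum in $I_n$, such that $\int\hat F\,\overline{\psi_n}=\|F\|_{I_n}$. Put
\[
\psi=\frac{4\psi_1+\psi_2-\psi_1^2\overline{\psi_2}}{2\sqrt5}.
\]
If $|z|=1$ and $|w|\leqslant1$, then $|4z+w-z^2\bar w|=|4+2i\operatorname{Im}(\bar zw)|\leqslant2\sqrt5$. By the maximum principle the same bound holds for $|z|\leqslant1$. So $|\psi|\leqslant1$. The spectrum of $\psi$ lies in $J$, and the cubic term is orthogonal to $\hat F$. Hence $2\sqrt5\,\|F\|_J\geqslant4\|F\|_{I_1}+\|F\|_{I_2}$.
\end{proof}

Call an integer $r\geqslant1$ \emph{good} if every $j$ with $|j-100r|\leqslant30$ is sparse. Say that a defect $k$ is \emph{clear at $r$} if no defect has distance from $k$ in the range $[X^{100r-22},X^{100r+22}]$.

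\begin{lemma}\label{lem:clear}
If $[X^{100r-20},X^{100r+20}]$ contains a defect, then there is a defect $k_r$ in $[X^{100r-21},X^{100r+21}]$ that is clear at all but $O(\log d)$ of the good integers $q<r$.
\end{lemma}

\begin{proof}
Let $I_q(k)$ be the interval with centre $k$ and radius $X^{100q+50}$. Start with the given defect $k$ and the interval $I_{r-1}(k)$. For $q=r-1,\dots,1$ in turn, we pass from $I_q(k)$ to a subinterval $I_{q-1}(k')$ centred at a defect $k'$.

If $q$ is not good, or if no defect has distance from $k$ in $[X^{100q-23},X^{100q+23}]$, take $k'=k$. In the second case the final centre, which lies in $I_{q-1}(k)$, will be clear at $q$.

Otherwise let $x_0=k$, and let $x_1$ be a defect whose distance $\Delta$ from $k$ lies in that range. Put $\varrho=X^{100q-50}$. As long as $F$ does not vanish on
\begin{equation}\label{eq:reflect}
I_{q-1}(x_l)+I_{q-1}(x_l)-I_{q-1}(x_{l-1}),
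\end{equation}
we can choose a defect $x_{l+1}$ within $3\varrho+h\leqslant4\varrho$ of $2x_l-x_{l-1}$. For $l\leqslant X^2$, the steps $x_l-x_{l-1}$ all have the same sign and have size between $\Delta/2$ and $2\Delta$.

Define $j$ by $X^{j-4}\leqslant\Delta/2<X^{j-3}$. Then $j$ is sparse, because $q$ is good. If the process reached $x_{X^2}$, we would have more than $X^2$ defects in distinct cells of level $j-4$ within an interval of length $X^j$. This is impossible, so $F$ vanishes on \eqref{eq:reflect} for some $l<X^2$. All the intervals involved lie in $I_q(k)$. By Lemma \ref{lem:three}, there is $k'\in\{x_{l-1},x_l\}$ with
\[
\|F\|_{I_{q-1}(k')}\leqslant\frac2{\sqrt5}\|F\|_{I_q(k)}.
\]

The norm of $F$ on the current interval never increases. It is at most $K$ at the start, and at least $\kappa$ at the end by Proposition \ref{prop:defects}(i). So the last case occurs $O(\log(K/\kappa))=O(\log d)$ times. Take $k_r$ to be the final centre.
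\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Let $\mathcal G$ be the finite set of good $r$ for which $[X^{100r-20},X^{100r+20}]$ contains a defect. By Proposition \ref{prop:sparse}, only $O(K/\kappa)$ integers are not good. So it suffices to prove that $|\mathcal G|\ll K\kappa^{-1}\log d$.

Repeatedly select the largest remaining $r\in\mathcal G$, and delete the smaller elements at which $k_r$ is not clear. This produces a set $\mathcal J\subset\mathcal G$ with $|\mathcal J|\gg|\mathcal G|/\log d$, such that $k_r$ is clear at $q$ whenever $q<r$ both lie in $\mathcal J$. We will show that $|\mathcal J|\leqslant2K/\kappa$.

For $r\in\mathcal J$, choose $\psi_r$ bounded by $1$, with spectrum in $[k_r-h_0,k_r+h_0]$, such that $\int\hat F\,\overline{\psi_r}\geqslant\kappa$. Let $\tilde s=s*\mathcal K_X$, and define
\[
\sigma_r=\tilde s\,\re(W\overline{\psi_r}),\qquad\nu_r=\prod_{q\in\mathcal J,\ q<r}(1-\sigma_q).
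\]
We have $|\sigma_r|\leqslant1$, so $\nu_r\geqslant0$. The spectrum of $\sigma_q$ lies within $2X$ of $\pm k_q$, and hence that of $\sigma_q\nu_q$ lies in $\pm[k_q/2,2k_q]$. If $q<r$, then $k_r$ is clear at $q$, so $\int\hat F\,\overline{\psi_r}\,\sigma_q\nu_q=0$. Since $\nu_r=1-\sum_{q\in\mathcal J,\,q<r}\sigma_q\nu_q$ and $\hat F=Wf$, it follows that
\begin{equation}\label{eq:gain}
\int f\,\re(W\overline{\psi_r})\,\nu_r\geqslant\kappa.
\end{equation}

Write $\omega=\omega_{1/X}$. We claim that
\begin{equation}\label{eq:eta}
|W|\,|1-s\tilde s\omega|\leqslant\eta\,\omega,\qquad\eta\ll d^{20}/X.
\end{equation}
Where $\dist(t,\Sigma)\leqslant1/X$, this follows from $|W(t)|\ll d^{20}\dist(t,\Sigma)$. Elsewhere $\omega=1$, and we combine the same bound with $|s-\tilde s|\ll(X\dist(t,\Sigma))^{-1}$.

Now consider the non-negative quantities $\mu_r=\int|f|\,\omega\,\nu_r$. Inserting the factor $1-\sigma_r$ decreases $\mu_r$ by
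\[
\int f\,s\tilde s\omega\,\re(W\overline{\psi_r})\,\nu_r\geqslant\kappa-\eta\mu_r,
\]
by \eqref{eq:gain} and \eqref{eq:eta}. The first of these quantities is at most $K$, and $\eta K\leqslant\kappa/2$. By induction, each factor decreases the integral by at least $\kappa/2$. The integral stays non-negative, so $|\mathcal J|\leqslant2K/\kappa$.
\end{proof}

\section{Proof of the main theorem}\label{sec:7}

We now assume that $a\geqslant0$. Let $j$ be given by Proposition \ref{prop:gap}, and put $n=X^{j-4}$. Note that $X^j\leqslant e^d$.

\begin{lemma}\label{lem:stretch}
Every integer $x$ with $a(x)\neq0$ lies within distance $n$ of a defect.
\end{lemma}

\begin{proof}
Let $y=X^{j-1}$ and $\tau(t)=(1-n\|t\|)_+$. We estimate
\[
\mathcal I=\int|f|\,\tau\,\omega_{1/y}
\]
in two ways.

\emph{Upper bound.} The function $\Omega=s\tau\omega_{1/y}$ is Lipschitz and supported on $\|t\|\leqslant1/n$. It satisfies $\Omega(0)=0$, $\|\Omega\|_1\leqslant1/n$ and $\|\Omega'\|_2^2\ll dy$. We have $\mathcal I=\sum_ka(k)\hat\Omega(-k)$.

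There is no defect in $[X^{j-20},X^{j+20}]$, so on this range $a$ agrees with a real periodic sequence $B(k)=\sum_{\theta\in\cU}\beta_\theta e(k\theta)$. By Lemma \ref{lem:periodic}, $|B|\leqslant M$ and $|\beta_\theta|\leqslant M$. Replacing $a(k)$ by $B(|k|)$ for all $k$ changes the sum by
\[
O\big(X^{j-20}\|\Omega\|_1+X^{-(j+20)/2}\|\Omega'\|_2\big)=O(X^{-10}).
\]
The new sum equals
\[
\lim_{\rho\uparrow1}\int\Omega(t)\Big(2\re\sum_{\theta\in\cU}\frac{\beta_\theta}{1-\rho e(t+\theta)}-B(0)\Big)dt.
\]
The terms with $\theta\neq0$ are $O(d^2)$ on the support of $\Omega$. The term with $\theta=0$ is $\beta_0$ times the sum of $1$ and the Poisson kernel, and the Poisson kernel contributes $\Omega(0)=0$ in the limit. So the new sum is $O(d^6/n)$, and
\begin{equation}\label{eq:upper}
\mathcal I\ll X^{-10}.
\end{equation}

\emph{Lower bound.} Suppose that the lemma fails, and let $x_0$ be the largest counterexample. The coefficients
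\[
\hat\tau(l)=\frac1n\Big(\frac{\sin(\pi l/n)}{\pi l/n}\Big)^2
\]
are non-negative and sum to $1$. So the sequence $b=a*\hat\tau$, whose transform is $f\tau$, takes values in $[0,M]$.

On $[x_0-n,x_0+n]$ the sequence $a$ satisfies the recurrence $T*a=0$, and $a(x_0)\ne0$. Hence $a$ cannot have $d^4$ consecutive zeros there. Since $a\geqslant0$, this gives $b(x_0)\gg d^{-4}$.

To the right of $x_0$, the sequence $a$ is supported within distance $n$ of $\Lambda$. As $j$ is sparse, the sum of $a$ over $(x_0,x_0+X^j]$ is $O(X^2n)$. The values of $a$ outside this interval contribute $O(\min(1,n/l))$ to $b(x_0+l)$ when $1\leqslant l\leqslant X^j/2$. Therefore
\[
\sum_{1\leqslant l\leqslant X^j/2}b(x_0+l)^2\ll X^2n.
\]

Let $P$ be given by Lemma \ref{lem:notch} for the set $\Sigma$ and the parameter $y$. Then $\deg P\leqslant X^j/2$ and $|P|\ll\omega_{1/y}$. Also $\hat P(0)\geqslant\frac12$ and $\sum_{l\geqslant1}|\hat P(l)|^2\leqslant1-\hat P(0)^2\leqslant4d/y$. By Cauchy--Schwarz,
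\[
\mathcal I\gg\Big|\int f\tau\,\overline P\,e(-x_0t)\,dt\Big|=\Big|\sum_{l\geqslant0}\overline{\hat P(l)}\,b(x_0+l)\Big|\geqslant\frac{b(x_0)}2-O\big(\sqrt{d/X}\big)\gg d^{-4}.
\]
This contradicts \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $f(t)=2g(2\pi t)$. Its coefficient sequence $a$ is even and takes values in $\{0,\dots,2M\}$, so all the results above apply with $2M$ in place of $M$. Take $d$ to be the larger of a suitable constant $d_0(M)$ and one more than the number of sign changes of $g$.

By Lemma \ref{lem:stretch} and Proposition \ref{prop:defects}(ii),
\[
2N=\sum_ka(k)\leqslant2M(2n+1)|\Lambda|\ll X^{j+m_*}.
\]
Proposition \ref{prop:gap} then gives
\[
\log N\ll K\kappa^{-1}(\log d)^2\ll\sqrt d\,(\log d)^3\log\log d.
\]
For large $N$ this forces $d>d_0(M)$, and solving for $d$ gives the stated bound.
\end{proof}

\begin{thebibliography}{99}
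\bibitem{Al} A. E. Alsalem, \emph{A proof of the inverse and strong Littlewood conjectures}, arXiv:2612.03970.
\bibitem{Ap} T. M. Apostol, \emph{Resultants of cyclotomic polynomials}, Proc. Amer. Math. Soc. 24 (1970).
\bibitem{Be} B. Bedert, \emph{An improved lower bound for a problem of Littlewood on the zeros of cosine polynomials}, arXiv:2407.16075.
\bibitem{BG} T. F. Bloom and B. Green, \emph{Remarks on the inverse Littlewood conjecture}, Q. J. Math. (2026); arXiv:2602.16482.
\bibitem{BEFL} P. Borwein, T. Erd\'elyi, R. Ferguson and R. Lockhart, \emph{On the zeros of cosine polynomials: solution to a problem of Littlewood}, Ann. of Math. 167 (2008).
\bibitem{Ca} D. G. Cantor, \emph{Power series with integral coefficients}, Bull. Amer. Math. Soc. 69 (1963).
\bibitem{Co} P. J. Cohen, \emph{On a conjecture of Littlewood and idempotent measures}, Amer. J. Math. 82 (1960).
\bibitem{Er1} T. Erd\'elyi, \emph{The number of unimodular zeros of self-reciprocal polynomials with coefficients in a finite set}, arXiv:1602.02284.
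\bibitem{Er2} T. Erd\'elyi, \emph{Improved lower bound for the number of unimodular zeros of self-reciprocal polynomials with coefficients in a finite set}, arXiv:1702.05823.
\bibitem{JS} T. Ju\v skevi\v cius and J. Sahasrabudhe, \emph{Cosine polynomials with few zeros}, Bull. Lond. Math. Soc. 53 (2021).
\bibitem{Ko1} S. V. Konyagin, \emph{On a problem of Littlewood}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981).
\bibitem{Ko2} S. V. Konyagin, \emph{On zeros of sums of cosines}, Math. Notes 108 (2020).
\bibitem{Li} J. E. Littlewood, \emph{Some Problems in Real and Complex Analysis}, Heath, Lexington, 1968.
\bibitem{MPS} O. C. McGehee, L. Pigno and B. Smith, \emph{Hardy's inequality and the $L^1$ norm of exponential sums}, Ann. of Math. 113 (1981).
\bibitem{Sa} J. Sahasrabudhe, \emph{Counting zeros of cosine polynomials: on a problem of Littlewood}, Adv. Math. 343 (2019).
\end{thebibliography}
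\end{document}
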